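\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\splin}{\mathrm{SL}_2(\mathbb{R})}
\newcommand{\genlin}{\mathrm{GL}_2^+(\mathbb{R})}
\AtBeginDocument{\def\Re{\operatorname{Re}}\def\Im{\operatorname{Im}}}

\title{A Holomorphic Retract in Genus $2$ Implies Even Zeros}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, for every $n$, a Teichm\"uller disk in $\cT_{2,n}$ is a holomorphic retract only if the odd order zeros of its quadratic differential are all marked. This is the genus two case of a conjecture of Gekhtman and Markovic. We also settle the five exceptional strata left open by Apisa, Aygun, Novikov and Zimmer, and we confine the possible counterexamples in higher genus to three explicit families of cyclic covers. We show that a retraction produces a Forni subspace, which we evaluate on the core curves of cylinders. When that subspace is trivial, we follow the retraction into a degeneration where a mapping class moves the surface arbitrarily little but shifts a period by a fixed amount.
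\end{abstract}

\tableofcontents

\section{Introduction}

The orbit of a quadratic differential under $\genlin$ projects to a Teichm\"uller disk in the Teichm\"uller space $\cT_{g,n}$. The disk is a holomorphic retract of $\cT_{g,n}$ exactly when the Carath\'eodory and Teichm\"uller metrics agree on it. Kra proved that this happens whenever every zero of odd order is a marked point \cite{Kra}; see also \cite[Thm.~4.1]{McM}. On the other hand, Markovic found disks that are not retracts, and deduced that Teichm\"uller space is not a convex domain \cite{Mar}. Gekhtman and Markovic then conjectured that Kra's condition is necessary \cite[Conj.~1.1]{GM}.

The conjecture was verified for $\cT_{0,5}\cong\cT_{1,2}$ in \cite{GM} and for $\cT_{0,6}\cong\cT_{2,0}$ in \cite{LS}. Recently, Apisa, Aygun, Novikov and Zimmer proved it in genus zero, and in genus one away from the Ornithorynque \cite{AANZ}. In higher genus their result concerns generic differentials. It leaves open the loci of covers of genus zero differentials, as well as five components of strata, three of which are in genus two. We prove

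\begin{theorem}\label{Gen2}
A Teichm\"uller disk in $\cT_{2,n}$ is a holomorphic retract if and only if every odd order zero of its quadratic differential is a marked point.
\end{theorem}

The two remaining exceptional components are in genus three, and we settle them too.

\begin{theorem}\label{Generic}
In every component of a stratum with an unmarked zero of odd order, the differentials that generate holomorphic retracts are contained in a finite union of proper invariant subvarieties.
\end{theorem}

Both statements follow from a result that does not depend on the genus.

\begin{theorem}\label{MainThm}
Let $g\ge2$. Suppose that $(X,\phi)$ has an unmarked zero of odd order and generates a holomorphic retract of $\cT_{g,n}$. Then, after forgetting the marked points,
$$X=\{y^d=P(x)\},\qquad \phi=\frac{dx^2}{P(x)},$$
where $P$ has simple roots and $(d,\deg P)$ is $(3,4)$, $(3,5)$ or $(5,3)$.
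\end{theorem}

These curves have genus three, four and four. We do not decide whether their disks are retracts, so in genus three and four we fall short of a complete classification.

The proof has two main ingredients. The first is Proposition~\ref{ForniProp}, which shows that a maximal family of retracts has a Forni subspace complementary to its tangent space. We combine it with a lemma from the work of Aulicino, Benirschke and Norton on zero Lyapunov exponents \cite{ABN}, which builds on \cite{Aul}: a Forni subspace vanishes on the core curve of every cylinder. Apisa and Wright reduced the conjecture to strata and to loci of covers \cite{AW}. There are infinitely many such loci, not all of them cyclic \cite{AB}, and it is the Forni subspace that cuts them down to a finite list. For Abelian differentials, subvarieties with such a complement were studied by Apisa \cite{Api}.

The second ingredient treats the exceptional strata. As in \cite{ABN}, we compute periods near a nodal surface. In our degenerations the nodes have odd order, so the plumbing is exact and the jump problem is not needed. The obstruction in \cite{Mar,AANZ} is local, and arises when the unmarked zero collides with another odd singularity. Ours is global. We move the unmarked zero around a node. This shifts the value of the retraction by a fixed amount, while on $\cT_{g,n}$ it acts as a multitwist about curves that can be made arbitrarily short.

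Section~\ref{PrelimSect} fixes notation, and Section~\ref{ForniSect} relates retractions to the Forni subspace. In Section~\ref{MainSect} we divide the problem into two cases and deduce the theorems. The cases are treated in Sections~\ref{Case1Sect} and~\ref{Case2Sect}.

\section{Preliminaries}\label{PrelimSect}

\subsection{Flat Geometry}

We write $x=(X,\phi)$ for a quadratic differential whose poles are simple and marked, and $\Sigma$ for its set of zeros and marked points. A point of order $k$ has cone angle $(k+2)\pi$, and we call it odd or even according to $k$. Our differentials always have an odd point. Hence the orientation cover $(\hat X,\omega)$ is connected. Let $J$ be its involution. All areas and integrals are taken on $\hat X$.

Let $V=H^1_-(\hat X,\hat\Sigma;\bR)$ be the space of classes negated by $J$. The class $[\omega]\in V_\bC$ gives period coordinates on the stratum, and we write $x+v$ for the nearby surface with periods $[\omega]+v$. Let $p\colon V\to H^1_-(\hat X;\bR)$ be the projection, and put $\langle u,v\rangle=\int u\wedge v$. The dimension of $\ker p$ is the number of even points in $\Sigma$. We represent classes in $V$ by closed forms that vanish near $\hat\Sigma$.

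The core curve of a cylinder $C$ has two lifts, which we orient by $\omega$. The \emph{twist class} $w_C\in V$ is dual to their sum. If $x$ is horizontally periodic, with cylinders $C$ of heights $h_C$, then $[\Im\omega]=\sum h_Cw_C$.

\subsection{Dynamics}

Every closed $\genlin$-invariant subset of a stratum is a finite union of invariant subvarieties \cite{EMM}. Let $\cM$ be one of these, and let $T\cM\subseteq V$ be its real tangent space. The space $p(T\cM)$ is symplectic \cite{AEM}, and half its dimension is the \emph{rank} of $\cM$. Let
$$E=p(T\cM)^\perp\subseteq H^1_-(\hat X;\bR).$$
This is a flat subbundle compatible with the Hodge decomposition \cite{Fil}. If all of its Lyapunov exponents vanish, then by Forni's formula \cite{FMZ} it lies in the \emph{Forni subspace}, the largest subspace on which the monodromy is contained in a compact group \cite{AEM}.

\begin{lemma}[{\cite[Lem.~4.4]{Aul}, \cite[Lem.~4.1]{ABN}}]\label{CoreLem}
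Every class in the Forni subspace vanishes on the core curve of every cylinder.
\end{lemma}

Set $\kappa(n)=n+2/n$ for odd $n$ and $\kappa(n)=n-4/n$ for even $n$. If the cone angles on $\cM$ are $n_j\pi$, then by \cite[Thm.~2]{EKZ} and \cite{AMY} the sum $\Lambda^-$ of the nonnegative exponents on $H^1_-$ satisfies
\begin{equation}\label{EKZ}
24\Lambda^-=\sum_j\kappa(n_j)+8\pi^2c_{\rm area}(\cM),
\end{equation}
where $c_{\rm area}$ is the area Siegel--Veech constant. In genus zero, the same theorem gives
\begin{equation}\label{EKZ0}
8\pi^2c_{\rm area}=\sum_j(4/n_j-n_j).
\end{equation}

\subsection{Retractions}

Let $x$ have area one, and write $[\omega]=a+ib$, so that $\langle a,b\rangle=1$. Its Teichm\"uller disk consists of the surfaces with periods $a+\lambda b$, for $\lambda\in\bH$. A \emph{retraction for $x$} is a holomorphic map $F\colon\cT_{g,n}\to\bH$ that equals $\lambda$ on this disk. We also regard $F$ as a function of period coordinates. Let $\cR$ be the set of differentials in a given stratum that admit a retraction after rescaling. It is $\genlin$-invariant, and it is closed by Montel's theorem.

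The derivative at $X$ of any holomorphic map $F\colon\cT_{g,n}\to\bH$ is a quadratic differential $h\phi$, with $h$ meromorphic. We normalize the pairing with Beltrami differentials so that
\begin{equation}\label{dF}
dF(v)=\int h\omega\wedge v\qquad\text{for }v\in V_\bC.
\end{equation}
The Schwarz lemma then reads
\begin{equation}\label{Schwarz}
\int|h||\phi|\le\Im F(X).
\end{equation}
If $F$ is a retraction for $x$, then $dF(b)=1$ gives $\int h|\phi|=\Im F$ at every point of the disk. Together with \eqref{Schwarz}, this forces $h=1$ along the disk.

\begin{theorem}[{\cite[Thm.~4.1]{GM}}]\label{Polyplane}
If $x\in\cR$ is horizontally periodic and has area one, then it has a retraction $F$ such that $F(x+v)=i+\langle a,v\rangle$ for every small complex linear combination $v$ of the twist classes of the horizontal cylinders.
\end{theorem}

\section{Retractions and the Forni Subspace}\label{ForniSect}

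\subsection{The Second Derivative of a Retraction}

Let $F$ be a retraction for $x$, and let $W\subset V$ be the space of classes orthogonal to $a$ and $b$. For $(\lambda,w)$ near $\bH\times\{0\}$ in $\bH\times W_\bC$, let $f(\lambda,w)$ be the value of $F$ at the surface with periods $a+\lambda b+w$. By \eqref{dF}, the term linear in $w$ vanishes. Thus
$$f(\lambda,w)=\lambda+D_\lambda(w,w)+O(|w|^3)$$
for a symmetric bilinear form $D_\lambda$ that is holomorphic in $\lambda$.

The form $D$ does not depend on the base point in the disk. Indeed, moving $x$ by an element of $\splin$ replaces $f$ by
$$m^{-1}\bigl(f(m(\lambda),\,m'(\lambda)^{1/2}w)\bigr)$$
for a real M\"obius transformation $m$, and the quadratic term of this function is $D_{m(\lambda)}$.

\begin{lemma}\label{PickLem}
Let $w\in W$. Then $\Im D_\lambda(w,w)\ge0$ for all $\lambda$. If $D_i(w,w)=0$, then $f(\lambda,\zeta w)=\lambda$ identically, and $x+sw\in\cR$ for all small real $s$.
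\end{lemma}

\begin{proof}
Suppose that $f(\lambda,\zeta w)=\lambda+c(\lambda)\zeta^k+O(\zeta^{k+1})$, where $k\ge2$ and $c\not\equiv0$. For real $s,t$ and small $\epsilon>0$, the function
$$G(\lambda)=f\bigl(\lambda,\epsilon(s+t\lambda)w\bigr)$$
is the restriction of $F$ to the Teichm\"uller disk of $x+\epsilon(s+it)w$. So it extends to a self-map of $\bH$, and the Schwarz lemma gives $\Im G-y\Re G'\ge0$, where $y=\Im\lambda$.

Fix $\lambda$ and choose $s,t$ with $s+t\lambda=e^{i\theta}$. The coefficient of $\epsilon^k$ in this inequality is
$$\Bigl(1-\frac k2\Bigr)\Im(ce^{ik\theta})-y\Re(c'e^{ik\theta})+\frac k2\Im(ce^{i(k-2)\theta})\ge0.$$
If $k\ge3$, the left side has mean zero in $\theta$. It then vanishes identically, and so does $c$. Hence $k=2$, and taking the mean gives $\Im c\ge0$. This proves the first claim.

If $D_i(w,w)=0$, then $D_\lambda(w,w)\equiv0$ by the open mapping theorem. Since $k\ge3$ is impossible, $f(\lambda,\zeta w)\equiv\lambda$. In particular, $F$ is a retraction for $x+sw$.
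\end{proof}

\begin{lemma}\label{RelLem}
The value $D_\lambda(w,v)$ depends only on $p(w)$ and $p(v)$.
\end{lemma}

\begin{proof}
We may take $\lambda=i$ and $w$ real. For small real $s$, the surface $x+sw$ is given by the form $\omega_s=\omega+sw$. Write $\phi_s=\omega_s^2$, and let $h_s\phi_s$ be the derivative of $F$ there. By \eqref{dF} and \eqref{Schwarz},
$$\int(|h_s|-\Re h_s)|\phi_s|\le\Im f(i,sw)-\Re\partial_\lambda f(i,sw)=O(s^2).$$
Away from $\Sigma$ we have $h_s=1+sh+O(s^2)$, and $h$ is meromorphic on $X$ because $h_0$ is constant. Since $|h_s|-\Re h_s=\frac12s^2(\Im h)^2+O(s^3)$, Fatou's lemma gives $\int(\Im h)^2|\phi|<\infty$.

On small circles about a pole of $h$, the mean of $(\Im h)^2$ is asymptotic to half the mean of $|h|^2$. Therefore $h\omega$ is square integrable, and so it is holomorphic on $\hat X$. Differentiating $\partial_vf(i,sw)=\int h_s\omega_s\wedge v$ at $s=0$ gives
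$$2D_i(w,v)=\int(h\omega+w)\wedge v.$$
The form $h\omega+w$ is smooth and closed, so the right side depends only on $p(v)$. The claim follows by symmetry.
\end{proof}

\subsection{Maximal Families of Retracts}

\begin{proposition}\label{ForniProp}
Let $\cM$ be a maximal invariant subvariety contained in $\cR$. Then $\ker p\subseteq T\cM$, and $E$ lies in the Forni subspace. Consequently, $T\cM$ contains the twist class of every cylinder.
\end{proposition}

\begin{proof}
Let $\cM^\circ$ be the set of points near which $\cR$ coincides with a single smooth sheet of $\cM$. It is open and has full measure in $\cM$. By Lemma~\ref{PickLem}, if $F$ is a retraction for a point of $\cM^\circ$ and $w\in W$ satisfies $D_i(w,w)=0$, then $w\in T\cM$. With Lemma~\ref{RelLem}, this gives $\ker p\subseteq T\cM$.

Assume by contradiction that $E$ has a positive Lyapunov exponent. By Fubini's theorem, there is a point of $\cM$ such that almost every rotation $x$ of it has the following properties:
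\begin{enumerate}
\item $x$ lies in $\cM^\circ$ and is recurrent under the Teichm\"uller flow;
\item some $u\in E$ has Hodge norm tending to infinity along the geodesic ray of $x$.
\end{enumerate}
Fix a retraction $F$ onto the disk of this point. A holomorphic function with nonnegative imaginary part has a finite limit along almost every ray, by Fatou's theorem. By Lemma~\ref{PickLem} and polarization, the same is true of the form $D_\lambda$. We may therefore choose $x$ so that, in addition, $D_\lambda(u,u)$ is bounded along its ray. This expression makes sense by Lemma~\ref{RelLem}.

Choose points tending to infinity along the ray whose images $x_j$ under mapping classes converge to $x$. Transporting $F$ and $u$, we obtain retractions $F_j$ for $x_j$ and classes $u_j\in E$. Rescale $u_j$ to have Hodge norm one at $x_j$. The forms $D^{(j)}$ associated with $F_j$ then satisfy $D^{(j)}_i(u_j,u_j)\to0$.

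After passing to a subsequence, $F_j$ converges to a retraction for $x$, and $u_j$ converges to a nonzero class $u_\infty\in E$. The limiting form satisfies $D_i(u_\infty,u_\infty)=0$. By the first paragraph, $u_\infty\in p(T\cM)$. This is impossible because $p(T\cM)$ is symplectic. Hence the exponents of $E$ vanish, and $E$ lies in the Forni subspace.

Finally, Lemma~\ref{CoreLem} shows that $p(w_C)\in E^\perp=p(T\cM)$ for every cylinder $C$. Since $\ker p\subseteq T\cM$, we get $w_C\in T\cM$.
\end{proof}

The last conclusion says that every cylinder is free, which was first deduced from Theorem~\ref{Polyplane}; see \cite[\S1.4]{AW}. The first two conclusions are the additional information that we need.

\section{Proof of the Main Theorem}\label{MainSect}

Let $\cM\subseteq\cR$ be a maximal invariant subvariety. By Proposition~\ref{ForniProp}, there are two cases.

\medskip
\noindent\textbf{Case 1.} $E=0$. Then $T\cM=V$, and $\cM$ is a component of a stratum.

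\smallskip
\noindent\textbf{Case 2.} $E$ is a nonzero subspace of the Forni subspace.
\medskip

The following two propositions are proved in Sections~\ref{Case1Sect} and~\ref{Case2Sect}.

\begin{proposition}\label{Case1Prop}
No component of a stratum with an unmarked zero of odd order is contained in $\cR$.
\end{proposition}

\begin{proposition}\label{Case2Prop}
In Case 2, after forgetting the marked points, every surface in $\cM$ has the form $(\{y^d=P(x)\},dx^2/P(x))$, where $P$ has simple roots and $(d,\deg P)$ is $(3,3)$, $(3,4)$, $(3,5)$ or $(5,3)$.
\end{proposition}

\begin{proof}[Proof of Theorems~\ref{Gen2}, \ref{Generic} and~\ref{MainThm}]
Theorem~\ref{Generic} follows from Proposition~\ref{Case1Prop}, because $\cR$ is a finite union of invariant subvarieties.

A differential as in Theorem~\ref{MainThm} lies in a maximal invariant subvariety of $\cR$, which satisfies Case 2 by Proposition~\ref{Case1Prop}. Proposition~\ref{Case2Prop} applies, and the pair $(3,3)$ gives curves of genus one. This proves Theorem~\ref{MainThm}.

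None of the three remaining families has genus two. Together with Kra's theorem, this proves Theorem~\ref{Gen2}.
\end{proof}

\section{Case 1}\label{Case1Sect}

A component of a stratum is \emph{unmergeable} if a pole cannot be merged with a zero in its closure. By \cite[Thm.~1.3]{AANZ}, Proposition~\ref{Case1Prop} holds except possibly for the unique unmergeable component of each of
$$\cQ(5,-1),\quad\cQ(4,1,-1),\quad\cQ(2,2,1,-1),\quad\cQ(9,-1),\quad\cQ(6,3,-1),$$
with any number of regular marked points added. Each of these strata has exactly one odd zero, which is therefore unmarked. The even zeros may or may not be marked. The first three strata are connected \cite{Lan}.

\subsection{Degenerate Surfaces}

Let $Y$ be a connected flat surface with three distinguished singularities $y_1,y_2,y_3$ of odd orders $k_1=-1$, $k_2$, $k_3$. Fix distinct points $u_1,u_2,u_3,m_1,\dots,m_l\in\bC$, an odd integer $k_0>0$, and even integers $e_i>0$, such that $k_0+\sum e_i=k_1+k_2+k_3+8$. Let $Z$ be the sphere carrying the differential
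$$\psi=r^2(z-\tau)^{k_0}\prod_i(z-m_i)^{e_i}\prod_j(z-u_j)^{-k_j-4}\,dz^2,$$
which is regular and nonzero at infinity.

Near $y_j$ and near $u_j$, the differentials can be written as $\xi^{k_j}d\xi^2$, with $\xi=0$ at $y_j$ and $\xi=\infty$ at $u_j$. There are no residue terms because the orders are odd. Fix a small $\epsilon>0$. When $\tau$ lies in a compact subset of $\bC\setminus\{u_j,m_i\}$ and $r$ is small, we can remove the sets $|\xi|<\epsilon$ from $Y$ and $|\xi|>\epsilon$ from $Z$, and glue the boundaries isometrically.

The result is a flat surface $X(r,\tau)$ with three seams $\nu_1,\nu_2,\nu_3$. Each coordinate $\xi$ is unique up to a root of unity, and we continue a choice analytically in $(r,\tau)$. As $r\to0$, the seams lie in disjoint annuli whose moduli tend to infinity.

\begin{table}[ht]
$$\begin{array}{c|c|c|c|c}
\text{Stratum}&Y&(k_1,k_2,k_3)&k_0&(e_i)\\\hline
\cQ(5,-1)&\cQ(-1^4)&(-1,-1,-1)&5&\\
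\cQ(4,1,-1)&\cQ(-1^4)&(-1,-1,-1)&1&(4)\\
\cQ(2,2,1,-1)&\cQ(-1^4)&(-1,-1,-1)&1&(2,2)\\
\cQ(9,-1)&\cQ(1,1,-1,-1)&(-1,1,1)&9&\\
\cQ(6,3,-1)&\cQ(1,1,-1,-1)&(-1,1,1)&3&(6)
\end{array}$$
\caption{The degenerations of the five exceptional strata. Regular marked points are placed on $Y$.}\label{GlueTable}
\end{table}

\begin{lemma}\label{GlueLem}
Each of the five components contains surfaces $X(r,\tau)$ with the data in Table~\ref{GlueTable}.
\end{lemma}

\begin{proof}
This is clear for the three connected strata. In the other two, write the divisor of $\phi$ as $3\Delta-o$, where $o$ is the pole. Each stratum has exactly two components, on which $h^0(\Delta)$ equals $1$ and $2$, respectively \cite{CM}.

We first check that the component with $h^0(\Delta)=1$ is mergeable. Take a differential in $\cQ(8)$ that is not a square, with zero $z$. If $h^0(3z)\ge2$, then $K_X\sim3z+q$ for some point $q$, and so $2q\sim2z$. Either $q=z$, or $z$ is a hyperelliptic Weierstrass point. In both cases $K_X\sim4z$, and the differential is a square. Hence $h^0(3z)=1$.

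The zero can be broken up into $(9,-1)$. It can also be broken up into $(6,2)$ and then into $(6,3,-1)$; see \cite{Lan}. The resulting components are mergeable, and they have $h^0(\Delta)=1$ by semicontinuity. So the unmergeable component is the one with $h^0(\Delta)=2$.

Now let $G_0(x,y)$ be a general cubic polynomial without the monomials $y^2$ and $y^3$. Let $H=y^3$ or $H=y^2(x+y)$, and set $G_t=G_0+txH$. For small $t\ne0$, the curve $X_t=\{G_t=0\}$ is a smooth plane quartic.

Let $q$ be the point at infinity of the line $x=0$, and let $\Delta$ be the divisor cut out by $H$ on the line at infinity. The line at infinity meets $X_t$ in $q+\Delta$. The line $x=0$ meets it in $3q+o$ for some point $o$. Hence the function $x$ has divisor $2q+o-\Delta$, and
$$\phi_t=\frac1x\Bigl(\frac{dx}{\partial_yG_t}\Bigr)^2$$
has divisor $3\Delta-o$. Since $x$ has polar divisor $\Delta$, we have $h^0(\Delta)=2$.

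As $t\to0$, the quartic degenerates to the union of the cubic $\{G_0=0\}$ and the line at infinity. These meet in three nodes, and $\Delta$ lies on the line away from the nodes. On the cubic, $\phi_t$ converges to a differential with a simple pole at $o$ and with orders $-1,1,1$ at the nodes.

The holonomy around each neck is $-1$. So the primitive of $\sqrt{\phi_t}$ that changes sign around the neck provides a coordinate $\xi$ as above. Cutting along $|\xi|=\epsilon$ and completing both sides by cones exhibits $(X_t,\phi_t)$ as one of the surfaces $X(r,\tau)$.
\end{proof}

\subsection{Periods}

Since the holonomy around each seam is $-1$, the Mayer--Vietoris sequence gives an orthogonal decomposition $V=V_Y\oplus V_Z$. The $V_Y$-component of the periods of $X(r,\tau)$ is the period class of $Y$, independently of $r$ and $\tau$.

The orientation cover of $Z$ is a torus branched over $u_1,u_2,u_3$ and $\tau$. Choose a base point $\tau_0$, and disjoint arcs from it to $u_1$ and $u_2$. They lift to a basis $\alpha,\beta$ of the homology of this torus. Write the corresponding periods of $\sqrt\psi$ as $rA(\tau)$ and $rB(\tau)$.

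As $\tau\to u_1$, the function $A$ is asymptotic to a nonzero multiple of
$$\frac{\Gamma(k_0/2+1)\,\Gamma(-1/2)}{\Gamma((k_0+1)/2)}\,(\tau-u_1)^{(k_0-1)/2}.$$
In particular, $A\not\equiv0$. Let $\ell_1$ and $\ell_2$ be loops that follow the two arcs and encircle $u_1$ and $u_2$. With suitable orientations, the Picard--Lefschetz formula gives
\begin{equation}\label{PL}
\ell_1\colon(A,B)\mapsto(A,B+2A),\qquad\ell_2\colon(A,B)\mapsto(A-2B,B).
\end{equation}
Thus $B/A$ is not constant. After a perturbation, we may assume that
\begin{enumerate}
\item $B(\tau_0)/A(\tau_0)\in\bQ(i)\setminus\bR$, and the absolute periods of $Y$ lie in $\bQ(i)$;
\item $A$ has no zeros along $\ell_1$;
\item neither $B$ nor any of the functions $A-2jB$, for integers $j\ge0$, has a zero along $\ell_2$.
\end{enumerate}
Then $|A|$ is bounded below along the paths $\ell_1^k$ and $\ell_2^k$, uniformly in $k\ge0$. So for a sufficiently small rational number $\rho>0$, the holomorphic family
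$$X_\tau=X\bigl(\rho/A(\tau),\tau\bigr)$$
is defined near all of these paths. On this family, the period of $\alpha$ is $\rho$ and the period of $\beta$ is $\rho B/A$.

\begin{lemma}\label{LeafLem}
If $X_{\tau_0}\in\cR$, then there is a holomorphic map $F\colon\cT_{g,n}\to\bH$ such that
$$F(X_\tau)=c_0+c\,\frac{B(\tau)}{A(\tau)}$$
along all of these paths, where $c_0\in\bC$ and $c\in\bR\setminus\{0\}$.
\end{lemma}

\begin{proof}
Let $x=X_{\tau_0}$. Both $x$ and $Y$ have absolute periods in $\bQ(i)$, so both are horizontally periodic. Rescale all surfaces by a constant so that $x$ has area one. Let $F$ be the retraction from Theorem~\ref{Polyplane}.

Write $b=b_Y+w$, with $b_Y\in V_Y$ and $w\in V_Z$. Taking $\epsilon$ small, we may assume that a core curve of each horizontal cylinder of $Y$ survives in $x$. Hence $b_Y$ is a combination of horizontal twist classes of $x$. So is $b$, and therefore so is $w$.

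We have $w(\alpha)=0$ and $w(\beta)\ne0$. It follows that
$$U=\{v\in V_Z: v(\alpha)=0\}=\bR w+(V_Z\cap\ker p),$$
and that $U$ is orthogonal to $b$. For $v\in U$, put $v'=v-\langle a,v\rangle b\in W$.

Theorem~\ref{Polyplane} gives $D_i(w',w')=0$. Since $p(v')$ is a multiple of $p(w')$, Lemma~\ref{RelLem} gives $D_i(v',v')=0$ for all $v\in U$. By Lemma~\ref{PickLem}, $f(\lambda,v')=\lambda$ for all small $v\in U$, and hence for all small $v\in U_\bC$. In other words,
$$F(x+v)=i+\langle a,v\rangle\qquad\text{for small }v\in U_\bC.$$

The periods of $X_\tau$ differ from those of $x$ by some $v\in U_\bC$. For such a class, $\langle a,v\rangle$ is a fixed nonzero real multiple of $a(\alpha)v(\beta)$. This proves the formula near $\tau_0$, and the general case follows by analytic continuation.
\end{proof}

\subsection{Moving the Unmarked Zero}

\begin{proof}[Proof of Prop.~\ref{Case1Prop}]
Assume by contradiction that one of the five components is contained in $\cR$. By Lemma~\ref{GlueLem} it contains the family $X_\tau$. Let $F$ be the function from Lemma~\ref{LeafLem}.

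The parameters $r$ and $\tau$ return to their initial values after the loop $\ell_1$. For some $N\ge1$, the gluing coordinates also return after $\ell_1^N$. So continuation along $\ell_1^N$ takes $X_\tau$ to $\gamma X_\tau$ for a mapping class $\gamma$ acting on $\cT_{g,n}$.

During this motion, the surface $Y$ and the pointed sphere $(\bP^1,u_j,m_i)$ are constant. The only point that moves is the zero $\tau$, and it is not marked. Therefore $\gamma$ is a product of powers of the Dehn twists about $\nu_1,\nu_2,\nu_3$.

By \eqref{PL} and Lemma~\ref{LeafLem},
\begin{equation}\label{Shift}
F(\gamma X_\tau)=F(X_\tau)+2Nc
\end{equation}
for $\tau$ near $\tau_0$. Both sides are holomorphic functions of the point $X_\tau\in\cT_{g,n}$, so \eqref{Shift} persists along $\ell_2^k$. Let $X_k$ be the surface at the end of that path. By \eqref{PL}, its parameter $r$ and the value of $F$ satisfy
$$r=\frac{\rho}{A(\tau_0)-2kB(\tau_0)}\to0,\qquad F(X_k)=c_0+\frac{cB(\tau_0)}{A(\tau_0)-2kB(\tau_0)}\to c_0.$$

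On $X_k$, the seams lie in disjoint annuli whose moduli tend to infinity. The fixed multitwist $\gamma$ can be realized inside these annuli with dilatation tending to one. So the Teichm\"uller distance from $X_k$ to $\gamma X_k$ tends to zero.

On the other hand, $\Im F(X_k)$ is bounded. By \eqref{Shift}, the hyperbolic distance from $F(X_k)$ to $F(\gamma X_k)$ is bounded away from zero. This contradicts the Schwarz lemma.
\end{proof}

\section{Case 2}\label{Case2Sect}

Throughout this section, $\cM$ satisfies Case 2. We forget the marked points other than the poles. This does not change $E$, and the conclusions of Proposition~\ref{ForniProp} continue to hold. Since every cylinder is free, the locus $\hat\cM$ of orientation covers is \emph{geminal} in the sense of \cite{AW}.

We use the following part of \cite[Thm.~8.1]{AW}. A geminal subvariety of rank at least two is either
\begin{enumerate}
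\item[(a)] a component of a stratum of Abelian differentials, or an Abelian or quadratic double, or
\item[(b)] a full locus of covers of a quadratic double of a genus zero stratum.
\end{enumerate}
In (b) the covering map is canonical, and every cylinder is the preimage of its image. In (a) the map from a generic surface to its minimal translation quotient has degree at most two \cite[\S3.1]{AW}.

\subsection{Covers of the Sphere}

\begin{lemma}\label{CoverLem}
The subvariety $\cM$ is a full locus of covers $\pi\colon X\to Y$, of degree $d\ge3$, of a genus zero stratum. Let $\Sigma_0\subset Y$ consist of the singularities and the branch values. Then the following hold.
\begin{enumerate}
\item Exactly one even zero of $X$ lies over each even point of $\Sigma_0$, and none lies over an odd point. In particular, the ramification indices over a pole are odd or equal to $2$.
\item The core curve of every cylinder in $Y\setminus\Sigma_0$ has connected preimage.
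\end{enumerate}
\end{lemma}

\begin{proof}
We first define a translation cover $\hat\pi\colon\hat X\to\hat Y$ for generic $x\in\cM$.

If $\cM$ has rank one, then $p(T\cM)$ is spanned by the twist classes of two nonparallel cylinders, so it is rational. The absolute periods of $\omega$ then form a lattice $L$, and we let $\hat Y=\bC/L$. In (b), let $\hat\pi$ be the given cover.

In (a), let $\hat Y$ be the minimal translation quotient. Its degree cannot be one. Otherwise $J$ would be the only involution negating $\omega$, so $\cM$ would be a component of a stratum and $E$ would vanish. Hence $\hat\cM$ is an Abelian double or the quadratic double of a hyperelliptic component, and the degree is two.

In every case $J$ descends to $\hat Y$, and $p(T\cM)=\hat\pi^*H^1(\hat Y;\bR)$. So $J$ acts by $-1$ on $H^1(\hat Y;\bR)$, and $Y=\hat Y/J$ is a sphere. Let $\pi\colon X\to Y$ be the induced map.

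Let $e$ be the number of even zeros of $X$, and $e_0$ the number of even points of $\Sigma_0$. Every even point of $\Sigma_0$ has an even zero above it, so $e\ge e_0$. Since $\ker p\subseteq T\cM$, the dimension of $\cM$ is $2g(\hat Y)+e$. This is at most $2g(\hat Y)+e_0$, the dimension of the stratum of $(Y,\Sigma_0)$. Therefore $e=e_0$. This proves (1) and shows that $\cM$ is a full locus of covers.

Since $E\ne0$, we have $d\ge2$. Suppose that $d=2$. Then $E$ is the cohomology of a double cover of $Y$ branched over at least four points of $\Sigma_0$. Because the locus is full, its monodromy contains a power of the Dehn twist about a curve enclosing exactly two of these points. This element acts on $E$ by a nontrivial transvection, which is impossible on the Forni subspace. Hence $d\ge3$, and (a) does not occur.

In (b), statement (2) holds because every cylinder of $\hat X$ is the preimage of its image. It remains to prove (2) in rank one, where $Y$ is a pillowcase.

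Let $\gamma$ be a core curve, and let $u\in H^1(\hat Y;\bZ)$ be dual to one of its lifts. The class $\hat\pi^*u$ is primitive, because $\hat\pi_*$ is onto $H_1(\hat Y;\bZ)$. Let $\gamma_1$ be a component of $\pi^{-1}(\gamma)$, of degree $m$ over $\gamma$. By Lemma~\ref{CoreLem}, the absolute twist class of $\gamma_1$ is pulled back from $\hat Y$. Pushing forward shows that it equals $(2m/d)\hat\pi^*u$. This class is integral, so
\begin{equation}\label{Degrees}
m\in\{d/2,\,d\}.
\end{equation}

Suppose that $\pi^{-1}(\gamma)$ has two components. Their absolute twist classes are equal, so some component of their complement in $X$ has trivial holonomy. The boundary of that component has total period zero, so it contains both curves. Hence the component is the whole preimage of one side of $\gamma$. By (1), every ramification index over the two poles on that side equals $2$.

Now choose $Y$ in its stratum so that a horizontal segment joins these two poles, and all other points of $\Sigma_0$ lie on the opposite horizontal segment. The preimage of the first segment consists of regular closed geodesics. By \eqref{Degrees}, $X$ is a single horizontal cylinder whose core curve has degree $d/2$.

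The absolute twist class of this cylinder is primitive. So the two lifts of its core curve are not homologous, and the core curve does not separate $X$. Therefore some saddle connection lies on both boundaries of the cylinder, and there is a closed geodesic that crosses the cylinder once. This geodesic has degree one over its image, which meets the first segment only once. By \eqref{Degrees} we get $d\le2$, a contradiction.
\end{proof}

The sum of the orders on $Y$ is $-4$. A simple closed curve that encloses points of total order $-2$ becomes the core curve of a cylinder when it is pinched far enough. Since the locus is full, we obtain the following condition.
\begin{equation}\label{Star}
\text{\emph{Every simple closed curve enclosing total order $-2$ has monodromy a $d$-cycle.}}
\end{equation}

\begin{lemma}\label{PermLem}
The degree $d$ is odd. The monodromies of the poles of $Y$ all have the same sign, and at most one of them has a fixed point. The monodromy of a regular branch value is a single cycle of odd length.
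\end{lemma}

\begin{proof}
Let $\sigma_1,\sigma_2,\sigma_3$ be the monodromies of three poles, taken as the first three members of a standard system of generators. By \eqref{Star}, the product of any two has sign $(-1)^{d-1}$. Multiplying the three resulting equations shows that $d$ is odd, and then the signs agree.

A regular branch value has a single nontrivial cycle by Lemma~\ref{CoverLem}(1). Applying \eqref{Star} to a curve enclosing it together with two poles shows that this cycle is an even permutation.

Identify the sheets with $\bZ/d$ so that $\eta=\sigma_1\sigma_2$ is the map $j\mapsto j+1$. For a permutation $\sigma$, let $S(\sigma)=\{\sigma(j)-j:j\in\bZ/d\}$. Twisting about the curve that encloses the first two poles shows that $\sigma_1\eta^k\sigma_3\eta^{-k}$ is a $d$-cycle for every $k$. In particular it has no fixed point. This says that
\begin{equation}\label{Disjoint}
S(\sigma_1)\cap S(\sigma_3^{-1})=\emptyset.
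\end{equation}
So $\sigma_1$ and $\sigma_3$ cannot both have a fixed point.
\end{proof}

\subsection{The Sum of the Exponents}

By Lemma~\ref{CoverLem}(2), a closed geodesic on $X$ is $d$ times as long as its image, while the area is multiplied by $d$. Hence $c_{\rm area}(\cM)$ is $1/d$ times the constant of the stratum of $Y$. Since the exponents on $E$ vanish, $\Lambda^-$ is the same for $X$ and for $Y$.

For a point $y\in\Sigma_0$ with cone angle $n\pi$ and ramification indices $e_i$, set
$$\delta(y)=\sum_i\kappa(e_in)-\kappa(n)+\Bigl(1-\frac1d\Bigr)\Bigl(n-\frac4n\Bigr).$$
Then \eqref{EKZ} and \eqref{EKZ0} give
\begin{equation}\label{Sum}
\sum_{y\in\Sigma_0}\delta(y)=0.
\end{equation}

We evaluate the terms using Lemma~\ref{CoverLem}(1). The \emph{type} of a pole is the list $\mu$ of its odd ramification indices. It is nonempty because $d$ is odd. Put $K(\mu)=\sum_{e\in\mu}(e+2/e)$. Then
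$$\begin{array}{ll}
\delta=K(\mu)-6+3/d&\text{at a pole of type }\mu,\\[2pt]
\delta=2e-2/e\ge16/3&\text{at a regular branch value of index }e,\\[2pt]
\delta\ge(1-1/d)\bigl((d+1)n-6/n\bigr)&\text{at a zero}.
\end{array}$$
Equality holds in the last line exactly when the zero is odd and totally ramified.

By Lemma~\ref{PermLem}, all poles but at most one have $K\ge11/3$, and hence $\delta\ge3/d-7/3$. The exceptional pole has $K\ge3$. The number of poles is four plus the sum of $n-2$ over the zeros. We therefore attach $n-2$ poles to each zero, and define
$$G(n)=\Bigl(1-\frac1d\Bigr)\Bigl((d+1)n-\frac6n\Bigr)+(n-2)\Bigl(\frac3d-\frac73\Bigr).$$
This function is strictly increasing in $n$, and $G(3)=3d-13/3+2/d$.

\begin{lemma}\label{Deg3Lem}
If $d=3$, then the surfaces in $\cM$ are as in Proposition~\ref{Case2Prop}, with $\deg P\in\{3,4,5\}$.
\end{lemma}

\begin{proof}
A transposition has a fixed point. So by Lemma~\ref{PermLem}, the monodromy of each pole is a $3$-cycle or is trivial. The corresponding values of $\delta$ are $-4/3$ and $4=-4/3+16/3$.

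Thus \eqref{Sum} says that the following contributions add up to $16/3$: an unbranched pole gives $16/3$, a regular branch value gives $16/3$, and a zero gives at least $G(n)\ge G(3)=16/3$. So there is exactly one such point. If it is a zero, it is simple and totally ramified.

The cover is therefore cyclic. By \eqref{Star}, the branched poles all have the same monodromy. Placing the distinguished point at infinity gives $y^3=P(x)$ and $\phi=dx^2/P(x)$, with $\deg P=3$, $4$ or $5$, respectively.
\end{proof}

\begin{lemma}\label{Deg5Lem}
If $d\ge5$, then $\Sigma_0$ consists of four poles. Either $d=5$ and the types are $(5),(5),(5),(5)$, or $d=45$ and the types are $(3),(3),(3),(3,3,5)$.
\end{lemma}

\begin{proof}
We have $G(n)\ge G(3)>10$, while $4(3/d-7/3)-2/3>-10$. By \eqref{Sum}, $Y$ has no zeros, and
\begin{equation}\label{Pillow}
\sum_{\text{four poles}}K(\mu)+\sum_{\text{regular}}\Bigl(2e-\frac2e\Bigr)=24-\frac{12}d.
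\end{equation}
Let $|\mu|$ be the sum of the entries of $\mu$. The monodromy of a pole has sign $(-1)^{(d-|\mu|)/2}$. So the four numbers $|\mu|$ agree modulo $4$. At most one of the four types contains the entry $1$.

Suppose first that $|\mu|\equiv1$. We have $K(1)=3$, $K(5)=27/5$, $K(9)=83/9$ and $K(1,1,3)=29/3$. Every other type has $K\ge11$. The left side of \eqref{Pillow} is less than $24$ only if there is no regular branch value and the types are
$$(1),(5),(5),(5),\qquad(5),(5),(5),(5),\qquad\text{or}\qquad(1),(5),(5),(9).$$
These give $d=5/2$, $5$ and $135/11$, respectively.

Now suppose that $|\mu|\equiv3$. Every pole has $K\ge11/3$, so every pole has $K<13$. The possible types are the following.
$$\begin{array}{c|ccccccc}
\mu&(3)&(7)&(1,1,1)&(1,3,3)&(11)&(1,1,5)&(3,3,5)\\\hline
K-\frac{11}3&0&\frac{76}{21}&\frac{16}3&\frac{20}3&\frac{248}{33}&\frac{116}{15}&\frac{136}{15}
\end{array}$$
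A regular branch value contributes either $16/3$ or at least $48/5$. By \eqref{Pillow}, these contributions and the entries of the table add up to $28/3-12/d$, which lies in $[104/15,\,28/3)$. The sums in this range are
$$\frac{152}{21},\quad\frac{248}{33},\quad\frac{116}{15},\quad\frac{188}{21},\quad\frac{136}{15}.$$
They give $d=63/11$, $33/5$, $15/2$, $63/2$ and $45$, respectively. The last sum arises only from the types in the statement.
\end{proof}

\subsection{Reduction to Cyclic Covers}

We exclude the remaining numerical solution by looking for a short closed geodesic, in the spirit of the window argument of \cite[\S5]{AN}.

\begin{lemma}\label{Deg45Lem}
The case $d=45$ does not occur.
\end{lemma}

\begin{proof}
Let $z_1,z_2$ be the simple zeros over two of the poles of type $(3)$. In every rational direction, $X$ is a single cylinder, and each of its boundary circles is glued to itself. Choose a direction in which $z_1$ and $z_2$ lie on opposite boundaries, and join them by a segment across the cylinder. This segment maps isometrically to a saddle connection of $Y$. Make it horizontal and of length one.

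The horizontal cylinder of $X$ now has circumference $90$. Say that $z_1$ and $z_2$ lie on its top. The \emph{displacement} of a regular boundary point $v$ is $v'-v\in\bR/90\bZ$, where $v'$ is the point glued to $v$.

The top boundary is a ribbon graph with two trivalent vertices and one face. So it is a hexagon with opposite sides glued. Its three edges have odd lengths adding up to $45$, and one of them has length $1$. Hence some edge has length $l\ge23$. Its two sides are $[0,l]$ and $[45,45+l]$, glued by $v\mapsto45+l-v$. Therefore every number in $(22,68)$ is a displacement on the top.

Suppose that one of these numbers is also a displacement on the bottom. Two parallel segments across the cylinder then close up to a regular geodesic, which we can perturb to avoid $\pi^{-1}(\Sigma_0)$. It crosses the cylinder twice, so it has degree one over its image. This contradicts Lemma~\ref{CoverLem}(2). Hence the displacement on the bottom is represented by a function $\Delta$ with values in $[-22,22]$.

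The bottom graph has vertices of valence $3,3,3,5$, so the bottom circle has $14$ sides. On each side, $\Delta$ has slope $-2$. For a corner $v$, let $\Delta^+(v)$ be the limit of $\Delta$ from the right. The map $v\mapsto v+\Delta^+(v)$ permutes the corners at each vertex cyclically, and the limit of $\Delta$ from the left at $v+\Delta^+(v)$ is $-\Delta^+(v)$. The jumps of $\Delta$ add up to $180$, so
$$\sum_v\Delta^+(v)=90.$$

The sum over the corners at a single vertex is a multiple of $90$. At a trivalent vertex it has absolute value at most $66$, so it is zero. Thus the five corners at the last vertex have sum $90$. Since $4\cdot22<90$, all five terms are positive.

These corners therefore cut the circle into five arcs $[v,v+\Delta^+(v)]$, and the first and last sides of each arc are glued together. An arc with one or two sides would produce a pole, and $X$ has no poles. So there are at least $15$ sides, a contradiction.
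\end{proof}

\begin{proof}[Proof of Prop.~\ref{Case2Prop}]
By Lemmas~\ref{Deg3Lem}, \ref{Deg5Lem} and~\ref{Deg45Lem}, it remains to treat a cover of the pillowcase given by four $5$-cycles with $\sigma_1\sigma_2\sigma_3\sigma_4=1$. We use the notation from the proof of Lemma~\ref{PermLem}.

None of the $\sigma_i$ has a fixed point, and $\sigma_1\sigma_2=\eta=(\sigma_3\sigma_4)^{-1}$. It follows that $S(\sigma_1)$ and $S(\sigma_3^{-1})$ are subsets of $\{2,3,4\}$.

Suppose that $\sigma_1$ is not a translation of $\bZ/5$. Then $j\mapsto\sigma_1(j)-3$ is an even permutation that moves each point by at most one step, and it is not a translation. So it is a product of two disjoint adjacent transpositions. This gives $S(\sigma_1)=\{2,3,4\}$, which contradicts \eqref{Disjoint}. The same argument applies to $\sigma_3^{-1}$.

Hence all four permutations are translations. They are given by four nonzero elements of $\bZ/5$ with sum zero, no two of which are opposite by \eqref{Star}. Up to order and a common factor, these are $1,1,1,2$. Placing the last pole at infinity gives $y^5=P(x)$ and $\phi=dx^2/P(x)$, with $\deg P=3$.
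\end{proof}

\end{document}
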